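\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sl}{\mathrm{Sl}}
\newcommand{\Gl}{\mathrm{Gl}}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\LARGE Differential independence of $q$-zeta values,\\[4pt] mock theta functions and $q$-Bessel series}\\[10pt]
Claude. Autonomous unpublished manuscript
\end{center}

\noindent\textbf{Abstract.} \textit{We prove that the odd $q$-zeta values and all their derivatives are algebraically independent functions of $q$, which settles a problem of Zudilin. We obtain similar theorems for mock theta functions and for the $q$-series of the figure-eight knot.}

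\bigskip

Throughout, $\HH$ is the upper half-plane, $q=e^{2\pi i\tau}$ and $\partial=d/d\tau$. A $q$-series is regarded as a function of $\tau\in\HH$.

\section{$q$-zeta values and related $q$-series}

The \textit{$q$-zeta values} are the series
$$\zeta_q(k)=\sum_{m\ge1}\frac{m^{k-1}q^m}{1-q^m}=\sum_{n\ge1}\sigma_{k-1}(n)q^n,\qquad k\ge1,$$
where $\sigma_{k-1}(n)=\sum_{d\mid n}d^{k-1}$. For $k\geq2$, the product $(1-q)^k\zeta_q(k)$ tends to $(k-1)!\,\zeta(k)$ as $q\to1^-$. The even $q$-zeta values are essentially Eisenstein series. They are polynomials in $\zeta_q(2),\zeta_q(4),\zeta_q(6)$, which satisfy Ramanujan's differential system and are algebraically independent over $\C(q)$ by a theorem of Mahler \cite{mahler}. The odd ones are not modular.

Zudilin \cite{zudilin} posed the problem of proving that the functions
$$\zeta_q(2),\ \zeta_q(4),\ \zeta_q(6),\qquad \zeta_q(1),\ \zeta_q(3),\ \zeta_q(5),\ \zeta_q(7),\ \dots$$
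are algebraically independent over $\C(q)$. This is the functional analogue of the conjecture on $\pi,\zeta(3),\zeta(5),\dots$ Pupyrev \cite{pupyrev} proved that the $q$-zeta values are linearly independent over $\C(q)$ and obtained partial results on algebraic independence. To our knowledge the problem has remained open.

We solve it in a stronger form. Functions are \textit{differentially independent} over a differential field (over $\C$, if none is named) when they and all their derivatives are algebraically independent over that field. A single function with this property is \textit{differentially transcendental}; otherwise it is \textit{differentially algebraic}. The differential transcendence degree is additive in towers. Hence differential independence over $\C$ persists over every differential field of differentially algebraic functions, such as the one generated by $\tau$, $q$ and the modular forms. We prove the following.
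\begin{itemize}
\item The odd $q$-zeta values are differentially independent (Theorem \ref{thzeta}).
\item Mock modular forms with weights in $\frac12+\Z$ are differentially independent exactly when their shadows are linearly independent (Theorem \ref{thmock}). In particular, Ramanujan's mock theta functions satisfy no algebraic differential equation.
\item Among the four $q$-Bessel series attached to the figure-eight knot, three are differentially independent and determine the fourth (Theorem \ref{thknot}). As a consequence, the area generating function of parallelogram polyominoes is differentially transcendental.
\end{itemize}
We know of no earlier proof of the last two statements. All three concern functions of $q$; we prove nothing about their values at algebraic points.

The method comes from Roques' computation \cite{roques} of the Galois groups of the basic hypergeometric equations, which rests on the density theorems of Etingof \cite{etingof} and Sauloy \cite{sauloy}. There the Birkhoff matrix is written down explicitly. If the Galois group were small, this matrix would carry some line onto a line independent of the variable, and the explicit formula rules this out.

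Our series contain no variable on which a $q$-difference operator could act. However, after the substitution $\tau\mapsto-1/\tau$, they satisfy linear difference equations in $\tau$ whose coefficients converge at $\infty$. The Birkhoff matrices of these equations are explicit $q$-series, so the argument of \cite{roques} can be adapted to them.

The continuation properties behind these equations are known, and go by the name of holomorphic quantum modularity; see \cite{lewiszagier,bettinconrey,zwegers,gk,ggm,gz}. Galois criteria for differential transcendence, in the tradition of H\"older and Ostrowski, are due to Hardouin \cite{hardouin} and Hardouin and Singer \cite{hs}. We prove directly the forms of them that we need.

Section 2 contains the Galois theory. Section 3 treats the $q$-zeta values and the mock modular forms, whose Galois groups are unipotent. Section 4 treats the $q$-Bessel series, whose Galois group is $\Sl_2(\C)$.

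\section{Galois theory for difference equations at infinity}

\subsection{Basic notions}\label{basic}

Let $K$ be the field of convergent Puiseux series in $1/\tau$. It is algebraically closed and stable under $\partial$. Fix an integer $N\ge1$ and let $\phi$ be the automorphism $\tau\mapsto\tau+N$ of $K$. The fixed field of $\phi$ is $\C$. Given a complex linear algebraic group $H$ and $A\in H(K)$, we consider the system
\begin{equation}\label{syst}
\phi(Y)=AY .
\end{equation}

\textit{Right and left solutions.} We work either in the \textit{upper} or in the \textit{lower} position:
\begin{itemize}
\item upper: $\Pi_\rho=\{\im\tau>\rho\}$ and $-\pi/2<\arg\tau<3\pi/2$;
\item lower: $\Pi_\rho=\{\im\tau<-\rho\}$ and $-3\pi/2<\arg\tau<\pi/2$.
\end{itemize}
Put $D^\pm_\rho=\Pi_\rho\cup\{\pm\re\tau>\rho\}$. With the chosen argument, each element of $K$ is a holomorphic function on $D_\rho^+\cup D_\rho^-$ for $\rho$ large. A \textit{right solution} $Y^+$ is an $H$-valued meromorphic solution of (\ref{syst}) on some $D^+_\rho$. A \textit{left solution} $Y^-$ is one on some $D^-_\rho$. In our applications both will be explicit.

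\medskip
\textit{Birkhoff matrix.} As in \cite{birkhoff}, this is $P=(Y^-)^{-1}Y^+$. It is meromorphic and $N$-periodic on $\Pi_\rho$.

\medskip
\textit{Change of variable.} Let $E$ be the field of functions meromorphic on some half-plane $\im\tau>\rho$. It carries $\phi$ and $\partial$, and it contains $K$ through the principal argument. Let $f_1,\dots,f_m$ be meromorphic on $\HH$ and let $k_j\in\frac12\Z$. By the chain rule, the derivatives of $\tau^{-k_j}f_j(-1/\tau)$ are obtained from the $(\partial^sf_j)(-1/\tau)$ by an invertible triangular matrix over $K$. Therefore, \textit{if the $f_j$ are differentially dependent, then the elements $\tau^{-k_j}f_j(-1/\tau)$ of $E$ are differentially dependent over $K$.}

\subsection{The Galois group}

Embed $H$ in some $\Gl_n$, and extend $\phi$ to $K[X,1/\det X]$ by $\phi(X)=AX$. We use one result of Picard--Vessiot theory \cite[Theorem 1.13]{ps}: if $\mathfrak m$ is maximal among the proper $\phi$-stable ideals, then its zero set is a torsor, for right multiplication, under a closed subgroup $G$ of $\Gl_n$ defined over $\C$. This is the \textit{Galois group} of (\ref{syst}). We denote its identity component by $G^\circ$.

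\begin{lem}\label{lemred}
Let $Y$ be an $H$-valued solution of (\ref{syst}) in a difference field containing $K$. One can choose $\mathfrak m$ so that $G\subset H$, so that $\dim G\le\operatorname{trdeg}_KK(Y)$, and so that $\phi(T)^{-1}AT\in G(K)$ for some $T\in H(K)$.
\end{lem}

\begin{proof}
The ideal of relations of $Y$ over $K$ is proper and $\phi$-stable. Choose $\mathfrak m$ containing it. As $K$ is algebraically closed, the zero set of $\mathfrak m$ is a coset $TG(K)$. It lies in the Zariski closure of $Y$ over $K$, which lies in $H$. This gives $T\in H(K)$, $G\subset H$ and the bound on $\dim G$.

If $Q\in\mathfrak m$, then $\phi(Q)$ vanishes at $T$, which means that $Q$ vanishes at $\phi^{-1}(AT)$. Hence $\phi^{-1}(AT)\in TG(K)$, and we apply $\phi$.
\end{proof}

\subsection{The Birkhoff matrix and the Galois group}

The next statement plays the part that the density theorem plays in \cite{roques}.

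\begin{prop}\label{propconn}
Let $G$ and $T$ be as in Lemma \ref{lemred}, and let $Y^\pm$ be right and left solutions with Birkhoff matrix $P$. Let $H$ act algebraically on $V$, an affine space or $\PP^1$, and suppose that $G^\circ$ fixes a point $x\in V(\C)$. Then the maps $x^\pm=(Y^\pm)^{-1}T\cdot x$ are periodic, they extend meromorphically to $\C$, and
$$P\cdot x^+=x^-\quad\text{on }\Pi_\rho .$$
\end{prop}

\begin{proof}
Put $B=\phi(T)^{-1}AT\in G(K)$ and $e=[G:G^\circ]$. All the $\phi^i(B)$ lie in the same component of $G$, so $B_e=\phi^{e-1}(B)\cdots\phi(B)B$ lies in $G^\circ(K)$. The matrices $Z^\pm=T^{-1}Y^\pm$ satisfy $\phi^e(Z^\pm)=B_eZ^\pm$. Hence
$$\phi^e(x^\pm)=(Z^\pm)^{-1}B_e^{-1}\cdot x=x^\pm .$$
So $x^\pm$ has period $eN$. Since it is meromorphic on a right or left half-plane, it extends to $\C$. The last formula follows from the definition of $P$.
\end{proof}

For additive equations we obtain the following criterion.

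\begin{prop}\label{propadd}
Let $y_1,\dots,y_m\in E$ satisfy $\phi(y_j)-y_j=r_j\in K$. In either position, let $y_j^\pm$ be holomorphic right and left solutions of these equations, of polynomial growth on $\pm\re\tau>\rho$. Put $p_j=y_j^+-y_j^-$. If the $y_j$ are differentially dependent over $K$, then there are $\Lambda_1,\dots,\Lambda_m\in\C[\partial]$, not all zero, such that $\sum_j\Lambda_jp_j$ is constant.
\end{prop}

\begin{proof}
For some $s$, the components of $Y=(\partial^iy_j)_{0\le i\le s,\,1\le j\le m}$ are algebraically dependent over $K$. This vector solves a system (\ref{syst}) for the additive group $H=\C^{m(s+1)}$. By Lemma \ref{lemred}, $G$ lies in the kernel of a nonzero linear form $\lambda$. Define $\Lambda_j$ by $\lambda((\partial^iu_j))=\sum_j\Lambda_ju_j$.

Let $h\in H$ act on $\C$ as translation by $\lambda(h)$. Proposition \ref{propconn}, with $x=0$, shows that the functions
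$$x^\pm=\lambda(T)-\sum_j\Lambda_jy_j^\pm$$
are periodic. They are holomorphic on a right or left half-plane and, by Cauchy's estimates, have polynomial growth there. They are therefore entire, and all their nonconstant Fourier coefficients vanish. So $\sum_j\Lambda_jp_j=x^--x^+$ is constant.
\end{proof}

\section{Differential independence of $q$-series: unipotent cases}

\noindent(\textbf{Case 1}) \underline{The odd $q$-zeta values.}

\medskip
We take $N=1$ and the upper position. For odd $k\ge1$, put
$$f_k(\tau)=\zeta_q(k),\qquad y_k(\tau)=\tau^{-k}f_k(-1/\tau),\qquad h_k=y_k-f_k .$$
The continuation of $h_k$ is known \cite{lewiszagier,bettinconrey}. We derive it from an integral of Faddeev's type, which also gives the bound we need.

\begin{lem}\label{lemh}
The function $h_k$ extends holomorphically to $\re\tau>0$, and $h_k(\tau)=O(|\tau|)$ for $\re\tau\ge1$.
\end{lem}

\begin{proof}
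Let $\mathcal C$ be the real line, indented by a small half-circle above $0$, and put
$$\psi(t)=\frac{t^{k-1}}{(e^t-1)(1-e^{-\tau t})}.$$
The integral $\int_{\mathcal C}\psi(t)\,dt$ is holomorphic for $\re\tau>0$.

Suppose that $0<\arg\tau<\pi/2$. The poles above $\mathcal C$ are $2\pi im$ and $2\pi im/\tau$, with $m\ge1$. Writing $\tilde q=e^{-2\pi i/\tau}$, the residues are respectively
$$-(2\pi im)^{k-1}\frac{q^m}{1-q^m}\qquad\text{and}\qquad\tau^{-k}(2\pi im)^{k-1}\frac{\tilde q^{\,m}}{1-\tilde q^{\,m}} .$$
Every $t\neq0$ with $\im t\ge0$ satisfies $\re t>0$ or $\re(\tau t)<0$. So $\psi$ is exponentially small on large upper half-circles staying at a fixed distance from the poles. Hence $\int_{\mathcal C}\psi(t)\,dt=(2\pi i)^kh_k(\tau)$.

For $\re\tau\ge1$, give the indentation the radius $1/|\tau|$. Its contribution is $O(1)$. For real $t$ we have $|1-e^{-\tau t}|\ge|1-e^{-t}|$, so $|\psi(t)|\le|t|^{k-1}/(4\sinh^2(t/2))$. The rest of $\mathcal C$ thus contributes $O(|\tau|)$.
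\end{proof}

\textit{Difference equation.} Let $u=\tau/(\tau+1)$. Modulo $\Z$ we have $u\equiv-1/(\tau+1)$ and $-1/u\equiv-1/\tau$. Since $f_k$ has period $1$, this gives
$$y_k(\tau+1)-y_k(\tau)=-(\tau+1)^{-k}\,h_k\Big(\frac{\tau}{\tau+1}\Big).$$
The right-hand side belongs to $K$, because $h_k$ is holomorphic at $1$.

\medskip
\textit{Right and left solutions.} The functions $y_k^\pm=y_k\mp f_k$ solve the same equation. We have $y_k^+=h_k$. Since $k$ is odd and $f_k(-\bar\tau)=\overline{f_k(\tau)}$, we also have $y_k^-(\tau)=-\overline{h_k(-\bar\tau)}$. By Lemma \ref{lemh}, these are right and left solutions of polynomial growth.

\medskip
\textit{Birkhoff matrix.} It reduces to $p_k=-2\zeta_q(k)$.

\begin{theo}\label{thzeta}
The functions $\zeta_q(1),\zeta_q(3),\zeta_q(5),\dots$ are differentially independent. Consequently, the functions $\zeta_q(2),\zeta_q(4),\zeta_q(6)$ and $(q\frac{d}{dq})^s\zeta_q(k)$, for $k$ odd and $s\ge0$, are algebraically independent over $\C(q)$.
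\end{theo}

\begin{proof}
Suppose that finitely many of the $f_k$ are differentially dependent. By Section \ref{basic} and Proposition \ref{propadd}, some nontrivial finite sum $\sum_k\Lambda_kf_k$ is constant. With the polynomials $L_k(n)=\Lambda_k(2\pi in)$, this reads
$$\sum_kL_k(n)\sigma_{k-1}(n)=0\qquad(n\ge1).$$
Fix $m\geq 1$ and take $n=mp$, where $p$ is a prime not dividing $m$. We get
$$\sum_kL_k(mp)(1+p^{k-1})\sigma_{k-1}(m)=0 .$$
This holds for infinitely many $p$, so it is a polynomial identity in $p$.

Let $w$ be the maximum of $\deg L_k+k-1$ over the $k$ with $L_k\ne0$, and let $S$ be the set of $k$ attaining it. For $k\in S$ let $c_k\neq0$ be the leading coefficient of $L_k$, doubled if $k=1$. The coefficient of $p^w$ gives
$$0=\sum_{k\in S}c_km^{w+1-k}\sigma_{k-1}(m)=m^w\sum_{d\mid m}\ \sum_{k\in S}c_kd^{1-k}.$$
As $m$ is arbitrary, M\"obius inversion yields $\sum_{k\in S}c_kd^{1-k}=0$ for all $d\ge1$. This is impossible, and the first assertion follows.

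The field $\C(q,\zeta_q(2),\zeta_q(4),\zeta_q(6))$ is a differential field of differentially algebraic functions. So the odd $q$-zeta values remain differentially independent over it. By Mahler's theorem its transcendence degree over $\C(q)$ is $3$, which gives the second assertion.
\end{proof}

\noindent\textbf{Remark.} MacMahon's generating function $M=\prod_{n\ge1}(1-q^n)^{-n}$ of plane partitions satisfies $q\frac{d}{dq}\log M=\zeta_q(3)$. It is therefore differentially transcendental, unlike the generating function of ordinary partitions.

\bigskip
\noindent(\textbf{Case 2}) \underline{Mock modular forms.}

\medskip
The metaplectic group consists of the pairs $(\gamma,\jmath)$, where $\gamma\in\Sl_2(\Z)$ has bottom row $(c,d)$ and $\jmath$ is a holomorphic square root of $c\tau+d$. A function $h$ \textit{has weight} $w\in\frac12\Z$ if $h(\gamma\tau)=\jmath^{2w}h(\tau)$ for all $(\gamma,\jmath)$ in some subgroup of finite index. \textit{Holomorphic modular forms} are also required to be holomorphic at the cusps.

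A holomorphic function $f$ on $\HH$ is a \textit{mock modular form of weight} $k\in\frac12\Z$ if there is a holomorphic modular form $g$ of weight $2-k$, with constant term $g_\infty$, such that
$$\hat f(\tau)=f(\tau)+\int_{-\bar\tau}^{i\infty}\frac{g(v)-g_\infty}{(v+\tau)^{k}}\,dv-g_\infty\,\ell_k(\tau-\bar\tau)$$
has weight $k$ and at most linear exponential growth at the cusps. Here $\ell_k(x)=x^{1-k}/(1-k)$ for $k\ne1$, and $\ell_1=\log$. We call $g$ the \textit{shadow} of $f$. It is the usual shadow \cite{zagierbourbaki,bfor} up to a nonzero factor and conjugation of the Fourier coefficients, neither of which affects linear independence.

If $g=0$, which is automatic for $k>2$, then $f$ is a weakly holomorphic modular form, and such forms are classically differentially algebraic. If $k=2$, then $f$ differs from such a form by a multiple of the Eisenstein series $E_2$. If $k$ is an integer $\le0$, then $\partial^{1-k}f$ differs from such a form by a constant, by Bol's identity. In all these cases $f$ is differentially algebraic. It remains to study
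$$k=1\qquad\text{and}\qquad k\in\{\tfrac32,\tfrac12,-\tfrac12,\dots\}.$$
We put $\kappa=2$ in the first case and $\kappa=\frac32$ in the second.

\medskip
\textit{Difference equation.} Let
$$F(\tau)=\hat f(\tau)-\int_{-\bar\tau}^{i}\frac{g(v)\,dv}{(v+\tau)^k}=f(\tau)+\int_i^{i\infty}\frac{g(v)-g_\infty}{(v+\tau)^k}\,dv-g_\infty\,\ell_k(\tau+i).$$
Then $F-f$ is holomorphic for $\im\tau>-1$, in particular at $0$. So $y(\tau)=\tau^{-k}F(-1/\tau)$ differs from $\tau^{-k}f(-1/\tau)$ by an element of $K$. The substitution $v\mapsto-1/v$ gives
$$y(\tau)=\tau^{-k}\hat f(-1/\tau)-\int_{-\bar\tau}^i\frac{\tilde g(v)\,dv}{(v+\tau)^k},\qquad\tilde g(v)=(-v)^{k-2}g(-1/v),$$
with principal branches. The function $\tilde g$ is again a holomorphic modular form of weight $2-k$. Choose for $N$ a common period of $\tau^{-k}\hat f(-1/\tau)$ and $\tilde g$. Then
$$y(\tau+N)-y(\tau)=-\int_i^{i+N}\frac{\tilde g(v)\,dv}{(v+\tau)^k}.$$
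Differentiate $\kappa-k$ times. As $k$ is not an integer $\le0$, a nonzero constant multiple $z$ of $\partial^{\kappa-k}y$ satisfies
\begin{equation}\label{eqmock}
z(\tau+N)-z(\tau)=-\tau^{-\kappa}\int_i^{i+N}\tilde g(v)\,(1+v/\tau)^{-\kappa}\,dv .
\end{equation}
The path is compact, so the right-hand side is an element of $K$.

\medskip
\textit{Right and left solutions.} We use the lower position, and its determination of the argument for $v+\tau$. Integrating along horizontal half-lines, put
$$z^\pm(\tau)=\int_i^{i\pm\infty}\frac{\tilde g(v)\,dv}{(v+\tau)^\kappa}.$$
Since $\kappa>1$ and $\tilde g$ is bounded on the line $\im v=1$, the function $z^\pm$ is holomorphic on $D_\rho^\pm$ and bounded on $\pm\re\tau>\rho$, for $\rho$ large. It solves (\ref{eqmock}) because $\tilde g$ has period $N$.

\medskip
\textit{Birkhoff matrix.} Write $\tilde g(v)=\sum_\nu c(\nu)e^{i\nu v}$, where $\nu$ runs over $\frac{2\pi}N\Z_{\ge0}$. Along any horizontal line in the lower half-plane, Laplace's formula gives $\int e^{i\nu x}x^{-\kappa}dx=2\pi i^\kappa\nu^{\kappa-1}/\Gamma(\kappa)$ for $\nu\ge0$. Termwise integration yields
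\begin{equation}\label{pmock}
z^+(\tau)-z^-(\tau)=\frac{2\pi i^\kappa}{\Gamma(\kappa)}\sum_{\nu>0}c(\nu)\,\nu^{\kappa-1}e^{-i\nu\tau}\qquad(\im\tau<-\rho).
\end{equation}
The appearance of such series in the lower half-plane goes back to Lawrence and Zagier \cite{lawrencezagier}.

We recall a standard fact on quasimodular forms, with its proof.

\begin{lem}\label{lemqm}
Let $h_{s,w}$ be finitely many holomorphic modular forms, where $s\geq0$ and $h_{s,w}$ has weight $w>0$. If $\sum_{s,w}\partial^sh_{s,w}$ is constant, then all the $h_{s,w}$ vanish.
\end{lem}

\begin{proof}
Let $(\gamma,\jmath)$ run over a subgroup of finite index suitable for all the forms. If $h$ has weight $w$, then $(\partial^sh)(\gamma\tau)$ is $\jmath^{2w+4s}$ times a polynomial in $c/\jmath^2$ of degree at most $s$. The coefficients of this polynomial depend only on $\tau$, and that of degree $s$ is $w(w+1)\cdots(w+s-1)h(\tau)$.

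The rows $(c,d)$ are Zariski dense in $\C^2$. For fixed $\tau$, so are the pairs $(\jmath,c/\jmath^2)$. Evaluating the given sum at $\gamma\tau$, we see that for each value of $w+2s$ the corresponding polynomials add up to zero. If one of the corresponding forms were nonzero, the one with the largest $s$ would give a nonzero leading coefficient.
\end{proof}

\begin{theo}\label{thmock}
Let $f_1,\dots,f_m$ be mock modular forms whose weights are all in $\frac12+\Z$, or all equal to $1$. They are differentially independent if and only if their shadows are linearly independent over $\C$.

In particular, a mock modular form is differentially transcendental if and only if its shadow is nonzero and its weight belongs to $\{1\}\cup(\frac12+\Z)$.
\end{theo}

\begin{proof}
Suppose that the shadows $g_j$ are linearly dependent. Nonzero modular forms of distinct weights are linearly independent, so there is a relation among shadows of one weight. The same combination of the $f_j$ has shadow zero, hence is differentially algebraic.

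Suppose now that the $g_j$ are linearly independent. Then the weights of the $f_j$ are at most $\frac32$, and the construction above applies to all of them with the same $\kappa$ and the same $N$. Assume that the $f_j$ are differentially dependent. By Section \ref{basic}, the $y_j$ are differentially dependent over $K$, and hence so are the $z_j$.

Proposition \ref{propadd} and (\ref{pmock}) provide polynomials $\Lambda_j$, not all zero, with
$$\sum_j\Lambda_j(-i\nu)\,c_j(\nu)=0\qquad(\nu>0).$$
Thus $\sum_j\Lambda_j(-\partial)\tilde g_j$ is constant. Group its terms by weight and by order of differentiation. Lemma \ref{lemqm} then gives a nontrivial linear relation among the $\tilde g_j$, hence among the $g_j$. This is a contradiction.

The last assertion follows from the case $m=1$ and the discussion of the other weights.
\end{proof}

\noindent\textbf{Remark.} Up to rational powers of $q$ and additive constants, Ramanujan's mock theta functions are mock modular forms of weight $\frac12$ with nonzero shadow \cite{zwegers,zagierbourbaki,bfor}. The generating function of the Hurwitz class numbers is one of weight $\frac32$ \cite{zagierclass}. All these functions are therefore differentially transcendental.

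\section{Differential independence of $q$-series: an irreducible case}

\noindent(\textbf{Case 3}) \underline{The $q$-Bessel series of the figure-eight knot.}

\medskip
Let $(q;q)_n=(1-q)\cdots(1-q^n)$. For $m\ge0$, put
\begin{align*}
a_m&=\sum_{n\ge0}(-1)^n\frac{q^{n(n+1)/2+mn}}{(q;q)_n^2},\\
b_m&=\sum_{n\ge0}(-1)^n\frac{q^{n(n+1)/2+mn}}{(q;q)_n^2}\Big(2m+1-4\zeta_q(1)+2\sum_{j=1}^n\frac{1+q^j}{1-q^j}\Big).
\end{align*}
We quote two facts from Garoufalidis, Gu and Mari\~no \cite{ggm}, where these series are called $g_m$ and $G_m$; see also \cite{gz}. The second is the factorization of the descendant state integrals, which extends a result of Garoufalidis and Kashaev \cite{gk}.
\begin{itemize}
\item[(F1)] Both sequences satisfy $u_{m+1}+u_{m-1}=(2-q^m)u_m$.
\item[(F2)] For $m,\mu\in\{0,1\}$, the function
$$\tau^{1/2}a_\mu(-1/\tau)\,b_m(\tau)-\tau^{-1/2}b_\mu(-1/\tau)\,a_m(\tau)$$
extends holomorphically from $\HH$ to $\C\setminus(-\infty,0]$.
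\end{itemize}
As $m\to\infty$, we have $a_m=1+O(|q|^m)$ and $b_m=2m+1-4\zeta_q(1)+O(m|q|^m)$, locally uniformly in $q$. By (F1), $a_mb_{m+1}-a_{m+1}b_m$ does not depend on $m$. Passing to the limit, we find
\begin{equation}\label{det}
a_0b_1-a_1b_0=2 .
\end{equation}

\begin{lem}\label{lembound}
Neither $a_1/a_0$ nor $b_1/b_0$ extends meromorphically across any interval of the real $\tau$-axis.
\end{lem}

\begin{proof}
Let $(u_m)$ be either sequence, and let $0<q<1$. Then $u_m$ is real, and positive for large $m$, locally uniformly in $q$. By (F1), no two consecutive terms vanish, and $u_{m-1}u_{m+1}<0$ whenever $u_m=0$ with $m\ge1$. So the number of sign changes of $(u_m)_{m\ge0}$ is finite, and it is locally constant in $q$ wherever $u_0\neq0$.

This number tends to infinity as $q\to1$. Indeed, let $m\ge2$ be such that $c=2-q^{m+1}<\sqrt2$. If $u_{m-2},\dots,u_{m+2}$ were all $\ge0$, then (F1) would give $u_m\le c\,u_{m\pm1}$, hence
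$$2u_m\le c\,(u_{m-1}+u_{m+1})\le c^2u_m .$$
This forces $u_m=u_{m\pm1}=0$, which is excluded. Likewise these five terms are not all $\le0$.

It follows that $u_0$ has infinitely many zeros in $(0,1)$. They are poles of $u_1/u_0$, so this quotient is not a rational function of $q$. On the other hand it belongs to $\Z[[q]]$, since $u_0,u_1\in\Z[[q]]$ and $u_0$ has constant term $1$.

By P\'olya's theorem \cite{polya}, a series in $\Z[[q]]$ is rational if it is holomorphic, apart from finitely many poles, on a simply connected domain of conformal radius $>1$ at $0$. If $u_1/u_0$ extended across an arc of $|q|=1$, it would be meromorphic on a simply connected domain strictly containing the unit disc. A large relatively compact subdomain would then satisfy these conditions, a contradiction.
\end{proof}

We take $N=1$ and the upper position. Define the $\Sl_2$-valued functions
$$J=\begin{pmatrix}a_0&b_0/2\\a_1&b_1/2\end{pmatrix},\qquad Y(\tau)=J(-1/\tau)\begin{pmatrix}\tau^{1/2}&0\\0&\tau^{-1/2}\end{pmatrix},\qquad W=YJ^{-1}.$$
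The entries of $W$ are the functions in (F2), multiplied by $\pm\frac12$. So $W$ is holomorphic on $\Omega=\HH\cup\{\re\tau>0\}$.

\medskip
\textit{Difference equation.} As in Case 1, the periodicity of $J$ gives $W(\tau/(\tau+1))=Y(\tau)Y(\tau+1)^{-1}$. Therefore
$$Y(\tau+1)=A(\tau)Y(\tau),\qquad A(\tau)=W\Big(\frac\tau{\tau+1}\Big)^{-1}\in\Sl_2(K).$$

\textit{Right and left solutions.} Let $D=\operatorname{diag}(i,-i)$. On $\HH$ we have $(-1/\tau)^{1/2}=i\tau^{-1/2}$, so $W(-1/\tau)=J(\tau)DY(\tau)^{-1}$. Hence
$$Y^+(\tau)=W(\tau),\qquad Y^-(\tau)=W(-1/\tau)^{-1}$$
are both obtained from $Y$ by right multiplication by a periodic matrix. They are a right and a left solution.

\medskip
\textit{Birkhoff matrix.} We obtain
$$P(\tau)=W(-1/\tau)W(\tau)=J(\tau)\,D\,J(\tau)^{-1}.$$
It acts on $\PP^1$ as an involution, whose fixed points are $[a_0:a_1]$ and $[b_0:b_1]$.

\begin{prop}\label{propirr}
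\begin{itemize}
\item[(i)] There are no meromorphic maps $x^\pm:\C\to\PP^1$ such that $Px^+=x^-$ on $\HH$.
\item[(ii)] There are no meromorphic maps $x^\pm:\C\to\slt(\C)$ such that $\partial P=x^-P-Px^+$ on $\HH$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Suppose that such maps exist. For a meromorphic map $x:\HH\to\PP^1$, put $(Rx)(\tau)=W(\tau)^{-1}x(-1/\tau)$. Then $R^2x=P^{-1}x=Px$, so $R^4$ is the identity. By Lemma \ref{lembound}, $x^+$ is not a fixed point of $P$. Its orbit under $R$ therefore consists of four distinct maps,
$$x^+,\quad Rx^+,\quad x^-,\quad Rx^- .$$
All four are points of $\PP^1(\mathcal M)$, where $\mathcal M$ is the field of meromorphic functions on $\Omega$. The homography $P$ permutes them. A homography is determined by the images of three points, so this one is defined over $\mathcal M$.

Its fixed points are then algebraic over $\mathcal M$. Hence they extend meromorphically across the positive real axis, outside a discrete set. This contradicts Lemma \ref{lembound}.

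(ii) The relation is a linear differential system for $P$. It would continue $P$ holomorphically across every real point that is not a pole of $x^+$ or $x^-$. The eigenlines of $P$ would be continued with it, again contradicting Lemma \ref{lembound}.
\end{proof}

To handle derivatives we use the connected groups $H_s=\Sl_2(\C[\varepsilon]/\varepsilon^{s+1})$, of dimension $3(s+1)$. For $s\ge1$, the group $H_s$ acts on $\PP^1$ through $H_0$. Through $H_1$ it also acts on $\slt(\C)$, by the affine maps
$$(g+\varepsilon g')\cdot x=gxg^{-1}+g'g^{-1}.$$
The next lemma is an elementary form of the dichotomy of Cassidy \cite{cassidy} used in \cite{hs}.

\begin{lem}\label{lemjet}
Let $s\ge1$ and let $G$ be a proper closed subgroup of $H_s$. Then $G^\circ$ has a fixed point in $\PP^1$ or in $\slt(\C)$.
\end{lem}

\begin{proof}
Let $G_0$ and $G_1$ be the images of $G^\circ$ in $H_0$ and $H_1$. If $G_0\ne\Sl_2(\C)$, then $G_0$ is connected and solvable, so it fixes a point of $\PP^1$.

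Suppose that $G_0=\Sl_2(\C)$. The kernel of $G_1\to G_0$ is a subspace of $\slt(\C)$ stable under conjugation, so it is $0$ or $\slt(\C)$. If it is $0$, then $G_1$ is reductive, and its affine action on $\slt(\C)$ has a fixed point.

Otherwise $G_1=H_1$. For $i=0,1$ and every $\xi\in\slt(\C)$, the Lie algebra of $G$ then contains an element congruent to $\varepsilon^i\xi$ modulo $\varepsilon^{i+1}$. Since $[\slt,\slt]=\slt$, taking brackets gives the same for all $i\le s$. So $G=H_s$, which was excluded.
\end{proof}

\begin{theo}\label{thknot}
The series $a_0,a_1,b_0$ are differentially independent.
\end{theo}

\begin{proof}
Fix $s\ge1$. For an $\Sl_2$-valued function $X$, put $X^{[s]}=\sum_{i=0}^s\varepsilon^i\partial^iX/i!$, which takes its values in $H_s$. The map $X\mapsto X^{[s]}$ is multiplicative and commutes with $\phi$. Thus $Y^{[s]}$ solves the system with matrix $A^{[s]}\in H_s(K)$. The $(Y^\pm)^{[s]}$ are right and left solutions of this system, with Birkhoff matrix $P^{[s]}$.

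Let $G\subset H_s$ be the group given by Lemma \ref{lemred} for $Y^{[s]}$. Suppose that $G\ne H_s$. By Lemma \ref{lemjet} and Proposition \ref{propconn}, there are maps $x^\pm$, meromorphic on $\C$ and with values in $\PP^1$ or in $\slt(\C)$, such that $P^{[s]}\cdot x^+=x^-$. This identity holds on $\Pi_\rho$, hence on $\HH$. It is one of the two relations excluded by Proposition \ref{propirr}. Therefore $G=H_s$.

It follows that the entries of $Y,\partial Y,\dots,\partial^sY$ generate a field of transcendence degree $3(s+1)$ over $K$. As $\det Y=1$, this field is generated by $Y_{11},Y_{21},Y_{12}$ and their derivatives of order at most $s$. Since $s$ is arbitrary, these three entries are differentially independent over $K$. We conclude by the change of variable of Section \ref{basic}.
\end{proof}

\noindent\textbf{Remark.} The fourth series $b_1$ is determined by (\ref{det}), so Theorem \ref{thknot} is optimal. The generating function of parallelogram polyominoes counted by area is \cite{klarnerrivest,delestfedou}
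$$\frac{a_1}{a_0}-1=q+2q^2+4q^3+9q^4+\cdots .$$
By Theorem \ref{thknot}, it satisfies no algebraic differential equation.

\end{document}
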